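\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tU}{\tilde{\mathcal{U}}}
\newcommand{\tB}{\tilde{\mathcal{B}}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Rational representations beyond $GL_2$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

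\begin{abstract}
Let $F$ be an algebraically closed field of characteristic $p\geq 7$.
The blocks of $GL_2(F)$ are positively graded, and are defined over the integers along with their simple modules.
We prove that the first property fails for every simple group of rank at least two, and that the second fails for every simple group outside types $A_1,B_2,G_2$.
For the latter groups, no flat lift to characteristic zero realises the third generation of Lusztig's characters.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, the representation theory of $GL_2$ is a reliable guide to that of other reductive groups.
One would like the same to be true in characteristic $p$, where $GL_2$ is now very well understood.
V. Miemietz and W. Turner defined an operator $\mathcal{C}_p$ on algebras with a self-dual bimodule.
They showed that its iterates, applied to the ground field, give the blocks of $GL_2$ up to a filtration \cite{MT1}, and subsequently removed the filtration \cite{MT2}.

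Two features of their description stand out.
First, the algebras are positively graded, each $p$-adic digit of a highest weight contributing a grading of its own.
Second, the characteristic of the field plays no part in the construction.
The number $p$ only counts vertices in a quiver, and the algebras and their simple modules are defined over $\ZZ$.
The epilogue of \cite{MT1} raises the general problem of grading modular representation categories.
It also asks for analogues for other groups, to be assembled from quantum groups in characteristic zero.

A similar hope attends G. Lusztig's generations of characters \cite{Lu}, which lead step by step from Weyl's characters to the simple ones.
Generation one belongs to the quantum group.
Later generations have been expected to belong to higher quantum groups, also in characteristic zero (see \cite{Wi}), and I. Angiono has constructed such algebras for $SL_2$ \cite{An}.

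In this paper we show that both features of $GL_2$ are already lost for $GL_3$, however large $p$ may be.

\bigskip

Here are the statements.
Let $G$ be a simple, simply connected group over an algebraically closed field $F$ of characteristic $p\geq 7$, with Coxeter number $h$.
Let $\pi$ be a finite ideal, for the strong linkage order, in the set of dominant weights linked to $0$.
We write $\cS(\pi)$ for the basic algebra of the category of $G$-modules whose composition factors have highest weights in $\pi$.
The inverse limit of these quasi-hereditary algebras describes the principal block.
A statement holds \emph{for large $\pi$} if it holds whenever $\pi$ contains a certain finite set, depending on $G$ and $p$.
A grading is \emph{positive} if it vanishes in negative degrees and is semisimple in degree zero.

\begin{thm}\label{graded}
Suppose $G$ has rank at least two.

(i) For large $\pi$, the algebra $\cS(\pi)$ has no positive grading. In particular, it is not isomorphic to the graded ring of its radical filtration.

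(ii) Suppose $p>h$. Every $\pi$ is contained in an ideal $\pi^+$ with the following property.
Any $\ZZ^d$-grading of $\cS(\pi^+)$ induces a grading of $\cS(\pi)$ whose degrees, after shifting the indecomposable projective modules, lie in a cyclic subgroup of $\ZZ^d$.
\end{thm}

When $p>h$, the principal block does have one grading, constructed by P. Achar and S. Riche \cite{AR}.
By (ii) there is no independent second grading compatible with it, whereas $GL_2$ has infinitely many.
Thus passing to an associated graded ring, as in \cite{MT1} or in the work of B. Parshall and L. Scott (see \cite{PS}), cannot in general be avoided if one wants a positive grading.

\bigskip

Let $R$ be a commutative Noetherian local ring with residue field $F$.
A \emph{lift} of an algebra, or of a module, is one over $R$ which is free of finite rank and has the given reduction.
Write a dominant weight as $\la=\la'+p^r\la''$, where $\la'$ is $p^r$-restricted, and put
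$$\chi^r_\la=\ch\big(L(\la')\otimes\Delta(\la'')^{(r)}\big),\qquad \chi^\infty_\la=\ch L(\la).$$
For large $p$ these are the characters $E^r_\la$ of \cite{Lu}.
A lift of $\cS(\pi)$ \emph{realises generation $r$} if, for each $\la\in\pi$, it has an $R$-free module whose reduction has character $\chi^r_\la$.
The usual integral form realises generation $0$, and for large $p$ the integral form of the quantum group realises generation $1$.
For $SL_2$, the algebras of Miemietz and Turner realise generation $\infty$.

Our main result is that, for other groups, this sequence stops.

\begin{thm}\label{lift}
Suppose $G$ is not of type $A_1$, $B_2$ or $G_2$, and $\pi$ is large.
If a lift of $\cS(\pi)$ to $R$ realises generation $r$, where $3\leq r\leq\infty$, then $p=0$ in $R$.
\end{thm}

The simple modules lift whenever an algebra is given over $R$ by a quiver, with relations in the arrow ideal.
Consequently no presentation of $\cS(\pi)$ by quiver and relations stays flat in characteristic zero, or even modulo $p^2$.
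There can be no characteristic-free construction like $\mathcal{C}_p$ for these groups.

\begin{cor}\label{schur}
Let $n\geq 3$. For all sufficiently large $d$, the Schur algebra $\cS(n,d)$ has no positive grading.
Nor does it lift, together with its simple modules, to any $R$ in which $p\neq 0$.
\end{cor}

\bigskip

Both proofs begin with the induction theorem of S. Arkhipov, R. Bezrukavnikov and V. Ginzburg \cite{ABG}, in its modular form \cite{AR}, \cite{HKS}.
We use it to recover, from the abelian category of $G$-modules alone, the representations of a Borel subgroup and the functor of tensoring with its nilradical.
Gradings and lifts are inherited by these data, and Theorem \ref{graded} follows quickly.

For Theorem \ref{lift} we analyse an arbitrary lift of the same data for $SL_3$.
Its thin modules determine $p$ points on a projective line, and the nilradical determines a symmetric curve of bidegree $(2,2)$ which links each point to the next.
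The divided powers define tangent vectors at these points.
The symmetry of the curve makes these vectors periodic, while the third generation makes a sum of $p$ equal ones vanish.
Studying an algebra through a curve of thin modules is an idea of M. Artin, J. Tate and M. Van den Bergh \cite{ATV}, see also \cite{VdB}.
The property of symmetric biquadratics that we use is classical, see \cite{Ba}.

\section{Setup}

Our reference for algebraic groups is \cite{Ja}. Modules are finitely generated.
We write $\Phi$ for the root system of $G$, and $\alpha_a$ for the simple roots.
The Borel subgroup $B$ corresponds to the negative roots. Its unipotent radical is $U$, with Lie algebra $\fn$.

If $p\neq0$ in $R$, then $p\neq 0$ in some Artinian quotient of $R$.
We therefore assume from now on that $R$ is Artinian, with maximal ideal $\fm$. In particular, idempotents lift.

\begin{lem}\label{levi}
Let $G'$ be the derived group of a standard Levi subgroup of $G$, with connected Dynkin diagram.
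If either Theorem \ref{graded}(i) or Theorem \ref{lift} holds for $G'$, then its conclusion holds for $G$.
\end{lem}

\emph{Proof.}
Let $J$ be the set of simple roots of $G'$.
Choose a dominant $\la\in\ZZ\Phi$ whose restriction to $G'$ is a large multiple of the sum of the positive roots of $G'$.
Let $\pi$ contain all dominant weights linked to $0$ and $\leq p\la$.
Factor out heredity ideals from $\cS(\pi)$ until only these weights remain.
Then cut down by the idempotent belonging to the weights in $p\la-\mathbb{N}J$.
The resulting algebra has, as a direct factor, the algebra $\cS(\pi')$ for $G'$, where $\pi'$ consists of the weights linked to $0$ and below the restriction of $p\la$.
On modules, the cutting functor takes the sum of the weight spaces in $p\la-\mathbb{N}J$; see \cite{CPS} and \cite[II.5.21]{Ja}.
It therefore carries the characters $\chi^r$ with highest weights in this set to the characters $\chi^r$ for $G'$.

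These operations preserve positive gradings, and cutting preserves lifts.
Suppose $\tilde S$ lifts $S$, and the primitive idempotent $e$ generates a heredity ideal of $S$.
Then $\tilde Se\otimes_Re\tilde S\to\tilde S$ is injective modulo $\fm$, hence split injective, and its cokernel lifts $S/SeS$.
Finally, a lifted module whose reduction is killed by $e$ is itself killed by $e$. $\square$

\bigskip

We need some standard facts about a finite dimensional algebra $S$, and bounded complexes $X,Y$ of projective $S$-modules.
Morphisms are taken in the homotopy category.

\begin{lem}\label{complexes}
(i) Suppose $S$ is $\ZZ^d$-graded. If $X$ is indecomposable and $\Hom(X,X[1])=0$, then $X$ is gradable.

(ii) Suppose $S,X,Y$ lift to $\tilde S,\tilde X,\tilde Y$. If $\Hom(X,Y[m\pm1])=0$, then $\Hom(\tilde X,\tilde Y[m])$ is a lift of $\Hom(X,Y[m])$.

(iii) Suppose $S$ lifts to $R$, and $\mathfrak a\subset R$ is an ideal of length one.
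A lift $X'$ of $X$ to $R/\mathfrak a$ has an obstruction $o(X')\in\Hom(X,X[2])$, which vanishes precisely when $X'$ lifts to $R$.
If $g:X\to Y$ lifts to a map $X'\to Y'$, then $o(Y')g=g\,o(X')$.
\end{lem}

\emph{Proof.}
(i) Take $X$ minimal. The automorphisms of its terms have a separable open orbit through $X$ in the scheme of differentials.
The torus $\mathbb T$ defining the grading preserves this orbit, so the stabiliser of $X$ in the semidirect product is an extension of $\mathbb T$ by $\mathrm{Aut}(X)$.
The latter is the product of the scalars and a unipotent group.
A maximal torus of the stabiliser is thus an extension of $\mathbb T$ by $\mathbb G_m$, and a splitting grades $X$.

(ii) Remove contractible summands from the Hom complex until its differential vanishes modulo $\fm$. Its terms in degrees $m\pm1$ are then zero.

(iii) The obstruction is the class of the square of any lift of the differential. $\square$

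\section{Algebraic constructions}

In this chapter $G$ has rank at least two. A \emph{box} is a set of weights
$$\Pi=\Big\{\la-\sum_a i_a\alpha_a \;\Big|\; 0\leq i_a\leq N_a\Big\},\qquad \la\in\ZZ\Phi .$$
The $B$-modules with weights in $\Pi$ are the modules over the finite dimensional directed algebra
$$\cU=\bigoplus_{\nu,\nu'\in\Pi}\Dist(U)_{\nu'-\nu}.$$
We call the elements of $\Pi$ vertices, and write $1_\nu$ for the corresponding idempotents.
Let $e_a\in\fn$ be the root vector for $-\alpha_a$.
The algebra $\cU$ is generated by the divided powers $e_a^{(m)}$, which we regard as arrows starting at the various vertices.
Each of these arrows spans a one dimensional space $1_{\nu'}\cU1_\nu$.
Products are composed from right to left.

Let $\cB$ be the $\cU$-$\cU$-bimodule for which $\cB\otimes_\cU M$ is the largest quotient of $\fn\otimes M$ with weights in $\Pi$.
For $\xi\in\fn$, let $\eps_\xi$ denote the element $m\mapsto\xi\otimes m$, starting at a given vertex.
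Every element of $\cB$ is uniquely a sum $\sum\eps_\xi a_\xi$, over a basis of root vectors $\xi$, with $a_\xi\in\cU$. We have
$$e_a\eps_\xi-\eps_\xi e_a=\eps_{[e_a,\xi]}.$$
The bimodule $\cB$ is generated by the elements $\eps_a=\eps_{e_a}$.
The right adjoint of $\cB\otimes_\cU-$ takes $M$ to the part of $\fn^*\otimes M$ with weights in $\Pi$.
It is exact, so it is given by a bimodule $\cB^\vee$ which is projective on the right, and $\cB=\Hom_{\cU^{op}}(\cB^\vee,\cU)$.

\begin{lem}\label{scalars}
Suppose all $N_a\geq2$. Every bimodule endomorphism of $\cB$ is a scalar.
Every bimodule map $\cB\to\cU$ is a multiple of the action map $\eps_\xi\mapsto\xi$.
\end{lem}

\emph{Proof.}
Such a map sends each $\eps_a$ to a multiple of $\eps_a$, respectively $e_a$, and so attaches a scalar to each edge of the box.
We have $e_a\eps_a=\eps_ae_a$.
If $a,b$ are adjacent in the Dynkin diagram, we have
$$e_b\eps_a-\eps_ae_b=\eps_be_a-e_a\eps_b .$$
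This is the only linear relation between its four terms, and $e_ae_b$, $e_be_a$ are independent.
Hence two consecutive edges carry the same scalar if their directions are equal or adjacent.
If $a,b$ are distinct and not adjacent, then $e_b\eps_a=\eps_ae_b$, so opposite edges of an $(a,b)$-square carry the same scalar.
As the diagram is connected, all the scalars agree. $\square$

\bigskip

Now suppose $p>h$. For a $B$-module $M$ with weights in $\ZZ\Phi$, put
$$\sI(M)=R\Ind_B^G(M^{(1)}).$$
If $M$ is a $G$-module, then $\sI(M)=M^{(1)}$, by the tensor identity and Kempf's vanishing theorem.
We use two published results.

The first is the induction theorem \cite{AR}, \cite{HKS}.
The functor $R\Ind_B^G$ is an equivalence from the triangulated category of $B$-modules generated by the characters $p\nu$, $\nu\in\ZZ\Phi$, to the bounded derived category of the principal block.

The second is that $H^*(B_1,F)\cong S(\fn^*)^{(1)}$, with $\fn^*$ in degree two \cite[II.12.12]{Ja}.

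Given $\Pi$, take $\pi$ so large that it contains the highest weights of all composition factors of the cohomology of $\sI(\nu)$, for $\nu\in\Pi$.
The derived category of $\cS(\pi)$ embeds fully in that of $G$, and $\cS(\pi)$ has finite global dimension.
We may therefore regard
$$\bP=\sI(\cU)=\bigoplus_{\nu\in\Pi}\bP_\nu,\qquad \bP_\nu=\sI(\cU1_\nu),$$
as a bounded complex of projective $\cS(\pi)$-modules.

\begin{prop}\label{borel}
Let $M$ be a $\cU$-module. Then $\Hom(\bP,\sI(M)[m])$ vanishes unless $m=2j\geq0$, when it is the part of $S^j(\fn^*)\otimes M$ with weights in $\Pi$.
In particular,
$$\End(\bP)^{op}=\cU,\qquad \Hom(\bP,\bP[2])=\cB^\vee,$$
and these generate the algebra $\bigoplus_m\Hom(\bP,\bP[m])$.
\end{prop}

\emph{Proof.}
By the induction theorem, we must compute $\Ext^*_B(\cU^{(1)},M^{(1)})$.
The Lyndon--Hochschild--Serre spectral sequence for $B_1$ has terms $\Ext^i_B(\cU1_\nu,S^j(\fn^*)\otimes M)$.
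Let $\mu$ be the lowest weight of $\Pi$.
All weights of $S^j(\fn^*)\otimes M$ are $\geq\mu$, and so are all weights in its minimal injective resolution.
On modules with such weights, $\Hom_B(\cU1_\nu,-)$ is the exact functor taking the $\nu$-weight space.
So only the terms with $i=0$ survive.
The last assertion holds because the spectral sequence is multiplicative. $\square$

\section{Gradings}

The following lemma is where rank one parts company with the other groups.

\begin{lem}\label{rigid}
Suppose $G$ has rank at least two, and all $N_a\geq4$.
Any $\ZZ^d$-grading of $\cU$, in which the $1_\nu$ have degree zero, can be shifted so that $\cU$ lies in degree zero.
\end{lem}

\emph{Proof.}
The arrows $e_a^{(m)}$ are homogeneous, since they span the spaces in which they lie.
Let $a\neq b$, and let $c=1-\langle\alpha_b,\alpha_a^\vee\rangle\leq4$.
The paths $e_a^ie_be_a^{c-i}$ from a given vertex satisfy just one linear relation, the Serre relation, and none of its coefficients vanishes.
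These paths therefore have the same degree.
It follows that the two paths round any unit square have the same degree.
After shifting, we may assume that every arrow $e_a$ has degree zero.

We show by induction on $m$ that every arrow $e_a^{(m)}$ has degree zero.
Choose $b$ adjacent to $a$. Then
$$e_a^{(m)}e_b-e_be_a^{(m)}=\sum_{i=1}^{\min(m,3)}\frac{(\mathrm{ad}\,e_a)^i(e_b)}{i!}\,e_a^{(m-i)}.$$
The right side is nonzero by the PBW theorem, and has degree zero by induction.
The two terms on the left are nonzero and homogeneous, so both have degree zero.
Every arrow $e_a^{(m)}$ occurs in such a relation. $\square$

\bigskip

\emph{Proof of Theorem \ref{graded}.}
By Lemma \ref{levi}, it is enough to prove (i) in rank two, where $h\leq6<p$. So we assume $p>h$ throughout.

Fix a box with all $N_a\geq4$, and a grading of an algebra $\cS(\pi)$ over which $\bP$ is defined.
By Proposition \ref{borel} and Lemma \ref{complexes}(i), the complexes $\bP_\nu$ are gradable.
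By Lemma \ref{rigid}, we can grade them so that $\cU$ lies in degree zero.
An indecomposable graded $\cU$-module is then concentrated in a single degree.

(i) Choose $\la,\mu\in\ZZ\Phi$ with $\Ext^1_G(L(\la),L(\mu))\neq0$; for instance, take $0$ and its reflection in the upper wall of the lowest alcove.
Let $\Pi$ contain the weights of $L(\la)$ and $L(\mu)$.
Restriction from $G$ to $B$ is fully faithful, so indecomposable $G$-modules stay indecomposable.
We can thus grade $L(p\la)$ and $L(p\mu)$ so that their images $L(\la)$, $L(\mu)$ under $\Hom(\bP,-)$ lie in degree zero.

Take a non-split graded extension of one of these two simple modules by a shift of the other.
Since $H^1(G_1,F)=0$, it has the form $M^{(1)}$, where $M$ is an indecomposable $G$-module.
Its image $M$ under $\Hom(\bP,-)$ lies in a single degree, so the shift is zero.
Hence both
$$\Ext^1(L(p\la),L(p\mu))\qquad\text{and}\qquad\Ext^1(L(p\mu),L(p\la))$$
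lie in degree zero. Both are nonzero, by contravariant duality.
Shifting the simple modules leaves the sum of these two degrees unchanged.
But for a positive grading, with the simple modules in degree zero, the two degrees would be nonzero and of the same sign.

(ii) By the induction theorem, we can choose $\Pi$ so that the triangulated category generated by the $\bP_\nu$ contains $L(\la)$ for all $\la\in\pi$.
Choose $\pi^+\supset\pi$ such that $\bP$ is defined over $\cS(\pi^+)$, and suppose this algebra is $\ZZ^d$-graded.
As $\cU$ lies in degree zero, the homogeneous components of $\cB^\vee$ are sub-bimodules.
By Lemma \ref{scalars} there is only one of them, of degree $\gamma$ say.
By Proposition \ref{borel}, the cohomology of the graded dg algebra $R\End(\bP)$ lies in degrees in $\ZZ\gamma$.
This dg algebra is therefore quasi-isomorphic to its subalgebra in those degrees, over which every graded dg module decomposes according to the cosets of $\ZZ\gamma$.

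The functor $R\Hom(\bP,-)$ is fully faithful on the category generated by the $\bP_\nu$.
So for $\la\in\pi$, the module $R\Hom(\bP,L(\la))$ is supported in a single coset, which we can shift to $\ZZ\gamma$.
All extensions between these simple modules then have degrees in $\ZZ\gamma$.
The same follows for the arrows of $\cS(\pi)$, and thus for $\cS(\pi)$. $\square$

\section{Thin modules}

In this chapter $G=SL_3$, and $\Pi$ is a strip, with vertices
$$(i,j)=\la-i\alpha_1-j\alpha_2,\qquad 0\leq i\leq 4p^2,\quad 0\leq j\leq3 .$$
We think of $i$ as a column and $j$ as a row, and write
$$e=e_1,\qquad f=e_2,\qquad g=[e,f],\qquad E=e^{(p)},\qquad \eps=\eps_1 .$$
The \emph{level} of $(i,j)$ is $k=i-j$. The level of an arrow, or of a unit square, is that of its initial vertex.
Congruences between integers are taken modulo $p$.

Our aim is to prove the following.

\begin{prop}\label{key}
Suppose $\cU$ lifts to an algebra $\tU$ over $R$, and $\cB$ lifts to a $\tU$-$\tU$-bimodule $\tB$.
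Suppose that $e^p=0$ and $E^p=0$ in $\tU$, wherever these paths are defined. Then $p=0$ in $R$.
\end{prop}

Here we have used the same letters for chosen lifts of the arrows.
The hypothesis is independent of the choice, and we may rescale the lifts by elements of $1+\fm$.
We write $\tU(a,b)$ for the set of elements leading from a given vertex $(i,j)$ to $(i+a,j+b)$.
It is free of rank $\min(a,b)+1$, and its reduction has basis $e^{(a-c)}g^{(c)}f^{(b-c)}$.

For $0\leq n<2p$, let $\nu=(n+1,0)$, and put
$$M_n=\tU1_\nu/\tU f1_\nu .$$
Right multiplication by $f$ is injective modulo $\fm$, so $M_n$ is free over $R$.
Its reduction has a basis of vectors $(-1)^jj!\,e^{(a)}g^{(j)}$, one at each vertex of level $k=n+1+a>n$.

From now on we look only at the columns $i\geq3p$, where every $M_n$ has rank one at every vertex.
Modulo $\fm$, the arrows of level $k$ act on $M_n$ as follows:
\begin{equation}\label{reduction}
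f=1,\qquad e=k-n,\qquad E=\lceil (k-n)/p\rceil .
\end{equation}
Thus $e$ acts invertibly if $k\not\equiv n$. It acts as zero if $k\equiv n$, because $e^p=0$.

\begin{lem}\label{points}
There are elements $x_n\in R$, indexed by $n\in\ZZ/p$ and reducing to $n$, with the following property.
After rescaling the arrows $e$, each $M_n$ has a basis in which $f$ acts as $1$, and $e$ acts at level $k$ as $x_k-x_n$.
\end{lem}

\emph{Proof.}
For a unit square $\sigma$ of level $k$, let $V_\sigma$ be the corresponding module $\tU(1,1)$, which is free on $fe$ and $ef$.
Its action on $M_n$ is a surjective linear form, and gives a point $[M_n]$ of the projective line of such forms.
This point reduces to $(k-n:k-1-n)$.

If $\sigma$ and $\sigma'$ share an edge, then multiplication by arrows identifies both $V_\sigma$ and $V_{\sigma'}$ with $\tU(2,1)$, or both with $\tU(1,2)$, as one checks modulo $\fm$.
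The resulting isomorphism of projective lines respects $[M_n]$, provided the two arrows used act invertibly on $M_n$.
This is always so when one square lies above the other.
When they lie side by side, it is so unless the left square has level $\equiv n$.

The composite of these isomorphisms round a $2\times2$ block of squares therefore fixes at least $p-2$ points with distinct reductions, and is the identity.
So all the projective lines are identified with a single one.
On this line $[M_n]$ is independent of the square, since an exceptional sideways step can be avoided by changing row.
It depends only on $n$ modulo $p$, because it is the zero of $fe$ in any square of level $\equiv n$.
Choose an affine coordinate $x$ in which $[M_n]$ has a coordinate $x_n$ reducing to $n$.

Choose bases of the $M_n$ in which $f$ acts as $1$. This leaves us one scalar for each $n$ and each column.
Fix a column of squares.
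The vertical isomorphisms identify all its modules $V_\sigma$ with one module $V$, which we identify with the polynomials in $x$ of degree at most one.
A horizontal edge of this column gives an element of $V$, namely $fe$ in the square above it, or equally $ef$ in the square below.
If the edge has level $k$, this element vanishes at $x_k$, so we can rescale the arrow to make it $x_k-x$.
The module $M_n$ gives a single linear form on $V$, which is a unit times evaluation at $x_n$.
We use the remaining scalars to remove these units.
By (\ref{reduction}), all choices can be made so that the rescalings lie in $1+\fm$. $\square$

\bigskip

For $a<p$, the module $\tU(a,b)$ is spanned by paths in $e$ and $f$.
Send such a path to the product of the polynomials $x_k-x$ over its horizontal edges.
A polynomial of degree less than $p$ is determined by its values at the $x_n$, so Lemma \ref{points} shows that we obtain a linear map
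$$\rho:\tU(a,b)\to R[x].$$
It is multiplicative, and its values have degree at most $a$.
It is injective, because modulo $\fm$ the image of $e^{a-c}g^cf^{b-c}$ has degree exactly $a-c$.

In each square, define $u,v\in V_\sigma$ by $\rho(u)=1$ and $\rho(v)=x$.
By injectivity, $u$ and $v$ commute with $e$, with $f$ and with each other. At level $k$ we have
\begin{equation}\label{uv}
fe=x_ku-v,\qquad ef=x_{k-1}u-v .
\end{equation}
A module on the rows $1,2,3$ will be called \emph{standard of type $n$} if it has rank one at each vertex, with a basis in which $f$ and $u$ act as $1$, and $v$ acts as $x_n$.
On such a module $e$ acts as $x_k-x_n$. The restriction of $M_n$ is an example.

\begin{lem}\label{jumps}
The arrows $E$ in rows $1,2,3$ can be rescaled to commute with $e$, $u$ and $v$, and so that the following holds, for certain units $\delta_k\in R$.
On any standard module of type $n$, the arrow $E$ acts by a scalar $A(k)$ depending only on its level, and
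$$A(k+1)-A(k)=\begin{cases}\delta_k&\text{if }k\equiv n,\\0&\text{otherwise.}\end{cases}$$
Moreover, $\delta_k+\delta_{k+p}+\dots+\delta_{k+(p-1)p}=0$ for some $k$.
\end{lem}

\emph{Proof.}
Both $Ee$ and $eE$ generate $\tU(p+1,0)$, so we can rescale to make them equal. One scalar per row remains at our disposal.
Let $A(i,j)$ be the action of $E$ on a standard module of type $n$. Then
\begin{equation}\label{across}
A(i+1,j)=A(i,j)\qquad\text{unless }k\equiv n .
\end{equation}
The module $\tU(p,1)$ has basis $Ef,fE$, and $e^{p-1}fe$ reduces to $Ef-fE$.
So $e^{p-1}fe=\alpha Ef-\beta fE$, for units $\alpha,\beta$ depending on the vertex. Hence
\begin{equation}\label{up}
\alpha A(i,j+1)-\beta A(i,j)=(x_k-x_n)\prod_{m=k}^{k+p-2}(x_m-x_n).
\end{equation}
The right side is a unit if $k-1\equiv n$, and is zero otherwise.

Compare (\ref{up}) at $(i,j)$ and at $(i+1,j)$, using a module $M_n$ for which $n\not\equiv k-1,k$ and $A(i,j)$ is a unit.
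Such a module exists, since by (\ref{reduction}) either $M_n$ or $M_{n+p}$ will do.
We find that $\beta/\alpha$ is constant along each row, and we use the remaining scalars to make $\alpha=\beta$.

Now $A(i+1,j+1)=A(i,j)$ on every standard module.
To see this, apply (\ref{across}) and (\ref{up}), passing through $(i+1,j)$ if $k\not\equiv n$, and through $(i,j+1)$ otherwise.
So $A$ depends only on the level.
For $k\equiv n$, equation (\ref{up}) at level $k+1$ shows that $A(k+1)-A(k)$ is a unit $\delta_k$ which is independent of the module.

The elements $uE-Eu$ and $vE-Ev$ lie in $\tU(p+1,1)=EV_\sigma$, and annihilate every $M_n$.
Using two modules $M_n$ of different types on which this arrow $E$ is invertible, we see that they are zero.

Finally, consider $M_0$. By (\ref{reduction}), just one of the $p$ factors of any path $E^p$ fails to act invertibly, and since $E^p=0$ that factor acts as zero.
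Thus $A(p^2)=A(2p^2)=0$. Summing the jumps between these levels gives the last assertion, with $k=p^2$. $\square$

\bigskip

We now bring in the bimodule, working in rows $1,2,3$ and columns $i>3p$.
Three root elements $\eps_\xi$ end at each such vertex.
Lift them to $\tB$, in such a way that $e\eps=\eps e$.
Let $N$ be the free $R[x]$-module on these lifts.
Given $w\in\tU(a,b)$ with $a\leq p-2$, write
$$w\,\eps_\xi=\sum_{\xi'}\eps_{\xi'}\,w_{\xi'\xi},$$
and let $w$ act on $N$ by the matrix $\big(\rho(w_{\xi'\xi})\big)$.
This action is multiplicative in the stated range. Setting $x=x_n$ recovers $\tB\otimes M_n$.

Modulo $\fm$, we have $N=\fn\otimes M$, where $M$ is the thin module over $F[x]$ on which $f=1$ and $e=k-x$.
It is filtered by three translates of $M$.
The translates by $(1,0)$, $(1,1)$, $(0,1)$ have $f=u=1$, and $v=x+1$, $x$, $x-1$ respectively.

\begin{lem}\label{curve}
There is a decomposition $N=N^+\oplus N^0\oplus N^-$ into modules of rank one at each vertex.
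They have bases in which $f=u=1$, and $v$ acts by polynomials $y^+,y^0,y^-\in R[x]$ reducing to $x+1,x,x-1$.
At $x=x_n$, they become standard summands of $\tB\otimes M_n$, of types $n+1,n,n-1$.
We have $y^0=x$, and there are units $t_n$, indexed by $n\in\ZZ/p$, such that
$$\frac{dy^+}{dx}(x_n)=\frac{t_{n+1}}{t_n}.$$
\end{lem}

\emph{Proof.}
The maps $f$ and $u$ are invertible on $N$, since they are so modulo the nilpotent ideal $\fm$.
They commute, so we can use them to identify the components of $N$ at all vertices.
As $v$ commutes with $f$ and $u$, it becomes a single $3\times3$ matrix $Y$ over $R[x]$.
By (\ref{uv}), $e$ acts as $x_k-Y$.
The eigenvalues of $Y$ modulo $\fm$ differ by units, so Hensel's lemma gives the eigenvalues $y^\bullet$ and the decomposition.

At $x=x_n$ the decomposition is preserved by $E$, which commutes with $u$ and $v$.
The relation $e^p=0$ gives $\prod_{k\in\ZZ/p}(x_k-y^\bullet(x_n))=0$.
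Only one factor is a non-unit, so
$$y^\pm(x_n)=x_{n\pm1},\qquad y^0(x_n)=x_n .$$

Fix a square, and let $Q(x,y)$ be the determinant of $v-yu$ on $N$, in the bases $\eps_\xi$.
It is a unit of $R[x]$ times $(y-y^+)(y-y^0)(y-y^-)$.
If $i(\xi)$ is the horizontal length of $\eps_\xi$, then the $(\xi',\xi)$ entries of $u$ and $v$ have degree at most $1+i(\xi)-i(\xi')$.
Hence $Q$ has degree at most three in each variable.
The polynomial $Q(x,x)$ has degree at most six, and vanishes at the $p\geq7$ points $x_n$, so it is zero.
Therefore $y^0=x$, and
$$Q=(y-x)Q_1,$$
where $Q_1$ has degree at most two in each variable. It reduces to a nonzero multiple of $(y-x)^2-1$.

We claim that $Q_1$ is symmetric.
Consider the polynomials of degree at most two in each variable which vanish at all the points $(x_n,x_{n\pm1})$.
The corresponding conditions over $F$ force divisibility by both $y-x-1$ and $y-x+1$, since $p>4$, and so define a one dimensional space.
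It follows that over $R$ the only solutions are the multiples of $Q_1$.
Now $Q_1(y,x)$ is a solution, so it equals $cQ_1(x,y)$, where $c^2=1$ and $c\in1+\fm$. Thus $c=1$, as claimed.

Put $t_n=\partial_yQ_1(x_n,x_{n+1})$, which is a unit.
The quadratic $Q_1(x_n,y)$ has roots $x_{n\pm1}$, so $\partial_yQ_1(x_n,x_{n-1})=-t_n$. By symmetry,
$$\partial_xQ_1(x_n,x_{n+1})=\partial_yQ_1(x_{n+1},x_n)=-t_{n+1}.$$
Differentiating the identity $Q_1(x,y^+(x))=0$ completes the proof. $\square$

\bigskip

\emph{Proof of Proposition \ref{key}.}
We work in row $1$, where the part of $\tB$ between two distinct vertices has rank at most one.
Thus
$$E\eps=\Lambda\,\eps E$$
for a unit $\Lambda$.
Since $e$ commutes with $E$ and $\eps$, and $\eps eE$ is a generator, $\Lambda$ is the same at every vertex of the row.

Take the element $\eps$ starting at level $k$, regarded as a vector in $N$, and let $\phi^\bullet(k)\in R[x]$ be its coordinate in $N^\bullet$.
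The relation $e\eps=\eps e$ gives
\begin{equation}\label{first}
(x_{k+1}-y^\bullet)\,\phi^\bullet(k)=(x_k-x)\,\phi^\bullet(k+1).
\end{equation}
Fix $n$. Let $A$ and $A^\bullet$ describe the action of $E$ on $M_n$, and on the summand of $\tB\otimes M_n$ given by $N^\bullet$.
The relation $E\eps=\Lambda\eps E$ gives
\begin{equation}\label{second}
A^\bullet(k+1)\,\phi^\bullet(k)=\Lambda\,\phi^\bullet(k+p)\,A(k)\qquad\text{at }x=x_n .
\end{equation}

We first use $N^0$ to show that $\Lambda=1$.
Since $y^0=x$, and the polynomials $x_k-x$, $x_{k+1}-x$ are comaximal non-zero-divisors, (\ref{first}) shows that
$$\phi^0(k)=(x_k-x)\psi,$$
with $\psi$ independent of $k$.
Modulo $\fm$, the projection onto $N^0$ is a unit multiple of the action map $\fn\otimes M\to M$, under which $\eps$ goes to $k-x$. So $\psi$ is a unit.
For $k\not\equiv n$, equation (\ref{second}) and Lemma \ref{jumps} now give
$$A^0(k)=A^0(k+1)=\Lambda A(k).$$
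But $A^0$ and $A$ have the same jumps, since both modules have type $n$, and these jumps are units. Hence $\Lambda=1$.

Next consider $N^+$.
Modulo $\fm$, the projection onto it is a unit multiple of the map $\fn\otimes M\to Fe_1\otimes M$. So each $\phi^+(k)$ is a unit.
We evaluate (\ref{first}) at $x_n$ if $k\not\equiv n$, and differentiate it at $x_n$ if $k\equiv n$.
By Lemma \ref{curve}, we obtain
$$\frac{\phi^+(k+1)}{\phi^+(k)}(x_n)=
\begin{cases}(x_{k+1}-x_{n+1})/(x_k-x_n)&\text{if }k\not\equiv n,\\ t_{n+1}/t_n&\text{if }k\equiv n.\end{cases}$$
The product of $p$ consecutive such ratios is $c_{n+1}/c_n$, where
$$c_n=t_n\prod_{m\in\ZZ/p,\ m\neq n}(x_m-x_n).$$
So (\ref{second}) reads $A^+(k+1)=(c_{n+1}/c_n)A(k)$.
The module for $A^+$ has type $n+1$, and comparing jumps at $k\equiv n$ gives
$$\delta_{k+1}=\frac{c_{k+1}}{c_k}\,\delta_k .$$
As $n$ was arbitrary, $\delta_k/c_k$ is constant. But $c_k$ depends only on $k$ modulo $p$, so $\delta_{k+p}=\delta_k$.
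The last assertion of Lemma \ref{jumps} becomes $p\,\delta_k=0$. Since $\delta_k$ is a unit, $p=0$. $\square$

\section{$GL_3$}

We can now assemble the proof of the main theorem.

\bigskip

\emph{Proof of Theorem \ref{lift}.}
The Dynkin diagram of $G$ contains one of type $A_2$. By Lemma \ref{levi}, we may assume $G=SL_3$.
Let $\omega_1,\omega_2$ be the fundamental weights, and choose $b\in\{6,7,8\}$ so that
$$\la=(1+p+p^2)\,\omega_1+b\,\omega_2$$
lies in $\ZZ\Phi$. The weights $\la_j=\la-j\alpha_2$, for $0\leq j\leq3$, are dominant.
Each $p\la_j$ is the sum of a $p^3$-restricted weight and $p^3\omega_1$, and $\Delta(\omega_1)$ is simple.
By Steinberg's tensor product theorem, $\chi^r_{p\la_j}=\ch L(p\la_j)$ for all $r\geq3$.

Let $\Pi$ be a box with highest weight $\la$ which contains the strip of the last chapter, and all weights of the four modules $L(\la_j)$.
Let $\pi$ be so large that $\bP$ is defined.
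Suppose $\cS(\pi)$ has a lift to $R$ which realises generation $r\geq3$.
Then the modules $L(p\la_j)=\sI(L(\la_j))$ lift, and so do their projective resolutions.

\emph{The complex $\bP$ lifts.}
By induction on the length of $R$, we may suppose that it has a lift $\bP'$ to $R/\mathfrak a$, where $\mathfrak a$ has length one.
Its obstruction $o$ lies in $\Hom(\bP,\bP[2])=\cB^\vee$.
By Proposition \ref{borel} and Lemma \ref{complexes}(ii), every endomorphism of $\bP$ lifts to $\bP'$.
So $o$ commutes with $\cU$, by Lemma \ref{complexes}(iii).
It thus defines a natural transformation $M\to\cB^\vee\otimes_\cU M$, or by adjunction a bimodule map $\cB\to\cU$.
By Lemma \ref{scalars}, this is $c$ times the action map, for some $c\in F$.

Every map $\bP\to L(p\la)$ likewise lifts to $R/\mathfrak a$, and $L(p\la)$ is unobstructed.
Hence the natural transformation vanishes on $L(\la)$.
But $\fn$ acts non-trivially on $L(\la)$, so $c=0$. Thus $\bP$ has a lift $\tilde\bP$ to $R$.

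\emph{The algebra $\cU$ and the bimodule $\cB$ lift.}
By the vanishing in odd degrees in Proposition \ref{borel}, and Lemma \ref{complexes}(ii),
$$\tU=\End(\tilde\bP)^{op}\qquad\text{and}\qquad\tB^\vee=\Hom(\tilde\bP,\tilde\bP[2])$$
are lifts of $\cU$ and $\cB^\vee$.
The bimodule $\tB^\vee$ is projective on the right, because its reduction is.
So $\tB=\Hom_{\tU^{op}}(\tB^\vee,\tU)$ is a lift of $\cB$.
Applying $\Hom(\tilde\bP,-)$ to a lift of $L(p\la_j)$, we also obtain a $\tU$-module $\tilde L_j$ which lifts $L(\la_j)$.

\emph{We have $e^p=0$ and $E^p=0$ in the strip.}
Fix a row $j\leq3$. Choose lifts of the arrows $e$, and lifts of the arrows $E$ and $E'=e^{(p^2)}$ which commute with them.
Since $\tU(a,0)$ has rank one, we can write
$$e^p=cE,\qquad E^p=c'E',$$
for scalars $c,c'\in R$.
They are constant along the row, because all these elements commute with $e$, and $eE$, $eE'$ are generators.

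The row begins at $\la_j$. The part of $L(\la_j)$ in this row is the simple $SL_2$-module of highest weight $(1+j)+p+p^2$.
Its weights occur at the columns
$$i_0+i_1p+i_2p^2,\qquad 0\leq i_0\leq1+j,\quad 0\leq i_1,i_2\leq1 .$$
The columns $p-1$ and $2p$ are missing, so $e^p$ and $E^p$ annihilate the highest weight vector of $\tilde L_j$.
On the other hand, $E$ and $E'$ send this vector to basis vectors. Therefore $c=c'=0$.

Cutting $\tU$ and $\tB$ down to the strip, we are in the situation of Proposition \ref{key}. We conclude that $p=0$ in $R$. $\square$

\bigskip

\emph{Proof of Corollary \ref{schur}.}
The algebra $\cS(3,d)$ is an idempotent subalgebra of $\cS(n,d)$, so we may assume $n=3$.
Its modules are the $SL_3$-modules whose composition factors have highest weights $\leq d\omega_1$.
One of the regular weights $0,\omega_1,\omega_2$ lies in $d\omega_1+\ZZ\Phi$.
By the translation principle \cite[II.7.9]{Ja}, its linkage class gives a direct factor of $\cS(3,d)$ which is Morita equivalent to some $\cS(\pi)$.
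The ideal $\pi$ is large when $d$ is large. Now apply Theorem \ref{graded}(i), and Theorem \ref{lift} with $r=\infty$. $\square$

\section{Epilogue}

We close by indicating what our theorems leave undecided.

\begin{remark}
We have not settled the second generation, for which the relation $E^p=0$ is unavailable.
In type $A$, the deformation of the affine Cartan matrix studied by B. Elias \cite{El}, specialised at a $p^{th}$ root of unity, is a natural candidate for realising it.
That deformation exists because the affine Dynkin diagram is a cycle.
Can the second generation be realised in any other type?
\end{remark}

\begin{remark}
Theorem \ref{lift} concerns algebras whose reduction is the block itself, as happens for the quantum group.
It does not exclude an algebra which has the characters $\chi^r_\la$, but no such relation to $G$.
Nor does it cover the types $B_2$ and $G_2$, where the strip has more root directions.
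Our arguments leave aside the primes $2$, $3$ and $5$ in all types.
\end{remark}

\begin{remark}
The theorem of \cite{MT1} describes an associated graded ring, and the conjecture stated there identifies that ring with the block.
By Theorem \ref{graded}, the analogue of the conjecture is false in every rank greater than one.
The analogue of the theorem may yet be true.
Is there a filtration of the principal block of $GL_3$, with a step for each $p$-adic digit, whose graded ring is obtained by iterating a single operator defined over the integers?
\end{remark}

\end{document}
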